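# The average-case exponent of p-pass Shellsort

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $p$ we determine the exponent of the average running time of $p$-pass Shellsort with optimal gaps. The running time is $n^{1+2/\nu_p+o(1)}$, where $\nu_p$ is an explicit rational number with $p+1\le\nu_p<p+4/3$. For three, four and five passes the exponents are $3/2$, $25/18$ and $57/43$. The exponent was previously known only for $p\le2$.

## 1. Introduction

Shellsort with gaps $h_1,\dots,h_p$, where $h_p=1$, makes $p$ passes. Pass $k$ applies insertion sort to each residue class of positions modulo $h_k$. Let $C_p(n)$ be the least expected number of comparisons on a uniformly random permutation of $n$ keys, over all choices of $p$ gaps. The gaps may depend on $n$. The numbers of comparisons and exchanges differ by at most $pn$.

### Previous results

- Knuth [7] showed that $C_2(n)=\Theta(n^{5/3})$.
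- Building on Yao [12], Janson and Knuth [5] proved $C_3(n)=O(n^{23/15})$. They conjectured an improvement that would give $O(n^{3/2})$.
- Jiang, Li and Vitányi [6] proved $C_p(n)=\Omega(pn^{1+1/p})$ and asked for the tight bound. Vitányi [11] gave the bound $\Omega(n\sum_k h_{k-1}/h_k)$, with $h_0=n$. Minimized over the gaps, it has the same exponent $1+1/p$.
- Du and Wan [2] recently showed that $\Theta(\log n)$ passes can achieve average cost $O(n\log n)$; see also [9, 13].
- Pang [9] proved $C_p(n)=O\big(pn(n^3\log n)^{1/(p+3/2)}\big)$ and left the optimal exponent open.

### The result

For a real number $\nu$, put $w_0=\nu$ and define

$$
x_k=w_{k-1}-\ell_k,\qquad S_{k,j}=\sum_{i=1}^{j}2^{-i}x_{k+1-i},\qquad
w_k=\min\Big\{2^{-k}\nu+S_{k,k},\ \min_{2\le j\le k}\frac{S_{k,j}}{1-2^{1-j}}\Big\}. \tag{1}
$$

Here $\ell_k=2$ unless stated otherwise. Then $x_p$ is a continuous, strictly increasing, piecewise linear function of $\nu$ with rational coefficients. Let $\nu_p$ be its zero.

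**Theorem.** *For every fixed $p\ge1$,*

$$C_p(n)=n^{1+2/\nu_p+o(1)},\qquad\text{and}\qquad p+1\le\nu_p<p+\tfrac43 .$$

*The lower bound holds for arbitrary gaps, decreasing or not. The upper bound is attained by explicit decreasing gaps.*

| $p$ | 2 | 3 | 4 | 5 | 6 | large |
|---|---|---|---|---|---|---|
| lower exponent from [6, 7] | 5/3 | 4/3 | 5/4 | 6/5 | 7/6 | $1+1/p$ |
| upper exponent from [5, 7, 9] | 5/3 | 23/15 | 23/15 | 19/13 | 7/5 | $1+3/p-O(p^{-2})$ |
| **true exponent** | **5/3** | **3/2** | **25/18** | **57/43** | **78/61** | $1+2/p-O(p^{-2})$ |

The formula $1+2/(p+1)$ is correct for $p\le3$ but fails at $p=4$. We do not determine the factor $n^{o(1)}$.

### Method

For the lower bound, a cheap run confines the displacement of most keys to a generalized arithmetic progression. An integration by parts shows that this progression must be dense in a long interval. The argument is related to perturbative lower bounds on fluctuations [1], and it uses the divergence identity familiar from Malliavin calculus [8].

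For the upper bound we use gaps with large common factors, as in [4, 10], and count keys below a threshold, as in [5, 12]. Each pass then acts as an exact averaging plus rounding errors. We prove square-root cancellation among these errors.

### Conventions

Positions and ranks are $0,\dots,n-1$. The keys are independent and uniform on $[0,n)$. We write $X_k(y)$ for the key at position $y$ after pass $k$. It is a continuous function of the input, and almost everywhere it is locally one input coordinate. Passes commute with nondecreasing maps of the key values. Constants may depend on $p$.

## 2. The recursion

In this section we allow any $0<\ell_1\le\dots\le\ell_p$ in (1). Define

$$\phi_0(\mu)=\mu,\qquad \phi_k(\mu)=\min\{\mu,\ (\phi_{k-1}(\mu)+x_k)/2\},\qquad \mu_k=\min\{\nu,2w_k\}.$$

**Lemma 1.**

(a) *We have $w_k\le w_{k-1}-\ell_k/2$. Hence the $x_k$ strictly decrease, and $w_k\le x_{k-1}-(\ell_k-\ell_{k-1})/2$ for $k\ge2$.*

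(b) *If $\mu\le x_k$ then $\phi_k(\mu)=\mu$. Otherwise $x_k<\phi_k(\mu)<\mu$.*

(c) *If $x_k>0$, then $\phi_k(\mu_k)=w_k$ and $x_k<w_k<\mu_k$. Moreover, $\phi_k(\mu)>\mu/2$ for $0<\mu<\mu_k$.*

(d) *We have $p+1\le\nu_p<p+4/3$.*

*Proof.* (a) The case $k=1$ is immediate. In general $S_{k,j+1}=(x_k+S_{k-1,j})/2$. If the first term in (1) attains $w_{k-1}$, then $w_k\le(w_{k-1}+x_k)/2$. If term $j$ attains it, then
$$(1-2^{-j})w_k\le S_{k,j+1}=(1-2^{-j})w_{k-1}-\ell_k/2 .$$

(b) This follows by induction, since the $x_k$ decrease.

(c) We have $\phi_k(\mu)=\min_{0\le j\le k}(2^{-j}\mu+S_{k,j})$. The term attaining $w_k$ in (1) shows that $\phi_k(\mu_k)\le w_k$. If $\mu_k=2w_k$, every term of the minimum is at least $w_k$. If $\mu_k=\nu$, then $\mu_k>x_1$, so $\phi_k(\mu_k)=2^{-k}\nu+S_{k,k}\ge w_k$.

Since $0<w_k<\nu$, we have $w_k<\mu_k$, and (b) gives $x_k<w_k$. The last assertion follows by scaling each term from $\mu_k$ to $\mu$, using $S_{k,j}>0$ for $j\ge1$.

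(d) At $\nu=\nu_p$, part (a) gives $2=w_{p-1}\le\nu-(p-1)$.

For the other bound, put $z_i=i+(1-2^{-i})/3$ and $\nu=z_{p-1}+2$. We show by induction that $x_k\ge z_{p-k}$; equality holds for $k=1$. Suppose it holds up to $k<p$, and put $i=p-k$ and $w=z_{i-1}+2$. Then $x_{k+1-s}\ge w+s-2+2^{-i}/3$ for $1\le s\le k$, so
$$S_{k,j}\ge(1-2^{-j})(w+2^{-i}/3)-j2^{-j}.$$
Since $\nu-w\ge k$ and $(j-w)2^{-j}\le2^{-i-2}$, every term in (1) is at least $w$. Thus $x_{k+1}\ge z_{i-1}$. Finally $x_p\ge0$, so $\nu_p\le\nu<p+4/3$. ∎

## 3. The lower bound

Suppose that $\alpha<2/\nu_p$, and that for infinitely many $n$ some gaps give at most $n^{1+\alpha}$ expected exchanges. We may assume that all gaps are at most $n$.

Fix $\nu>\nu_p$ with $2/\nu>\alpha$, and put $B=n^{1/\nu}$. Use (1) with this $\nu$ and $\ell_k=2$. Then $x_1,\dots,x_p>0$ and $w_{p-1}>2$. We derive a contradiction.

### 3.1 Displacement sets

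Write $I(d)=\mathbb Z\cap[-B^d,B^d]$, and define the sumsets
$$P_k=\sum_{i>k}h_i\,I(2)\qquad(0\le k\le p-1).$$

Let $Y_0,\dots,Y_p$ be the successive positions of a uniformly chosen key, so that $Y_p$ is its rank. Call the key *tame* if $Y_k-Y_{k-1}\in h_kI(2)$ for all $k$. An exchange moves two keys by one step each, so by Markov's inequality the key is tame with probability $1-o(1)$. A tame key satisfies $Y_k\in Y_p+P_k$.

By a diagonal argument, pass to a subsequence of $n$ along which all the limits
$$\xi_i=\lim\log_Bh_i,\qquad \omega_k(d)=\lim\log_B|P_k+I(d)|\quad(d\ge0)$$
exist. Each $\omega_k(\cdot)$ is nondecreasing and 1-Lipschitz, and $\omega_k(d)\ge d$. Put
$$\omega_k=\omega_k(0),\qquad u_k=\max\{d:\omega_k(d)=\omega_k\}.$$
Informally, $P_k$ has size $B^{\omega_k}$ and consists of clusters of width $B^{u_k}$. For $1\le k\le p-1$ and real $d$, put
$$a_k=2+\omega_k-\omega_{k-1}\in[0,2],\qquad f_k(d)=\min\{2,\ a_k+(d-u_k)^+\}.$$

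**Lemma 2.**

(a) *Let $0\le d'<d$. If an interval of length $O(B^d)$ contains $B^{d-o(1)}$ points of $P_k+I(d')$, then $\omega_k(d)=\omega_k(d')$.*

(b) *Let $d\ge0$. For every integer $y$ and every interval $J$ of length $O(B^d)$,*
$$|(y+h_kI(2))\cap(J+P_k)|\le B^{f_k(d)+o(1)}.$$

(c) *We have $u_0\ge\nu$, all $u_k\ge2$, and $u_{p-1}=\omega_{p-1}=2$.*

(d) *Either $\omega_k=u_k$ or $\omega_k\ge u_k+2$. The first alternative holds for $k=0$.*

Call level $k$ *solid* in the first case of (d), and *split* in the second.

*Proof.* A sum $Q$ of boundedly many symmetric arithmetic progressions satisfies $|Q+Q|=O(|Q|)$.

(a) Let $Q=P_k+I(d')$, and let $Z$ be its points in the interval. Choose a maximal $F\subseteq Q$ whose spacing exceeds the length of the interval. Then $|F||Z|\le|Q+Q|$, while $|Q+I(d)|=O(|F|B^d)$.

(b) Let $Q=P_k+I(d)$ and $Q'=Q+h_kI(2)=P_{k-1}+I(d)$. It suffices to bound the size of $E=\{c\in I(2):z+ch_k\in Q\}$ for each integer $z$.

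Fix a representation $v=q+c'h_k$ of each $v\in Q'$. Consider the map
$$(v,c)\mapsto(q+z+ch_k,\ c'-c)$$
on $Q'\times E$. Its value determines $v+z$, hence $v$, $c'$ and $c$. So it is injective, and $|E||Q'|=O(B^2|Q|)$. Now use $\omega_k(d)\le\omega_k+(d-u_k)^+$, $\omega_{k-1}(d)\ge\omega_{k-1}$, and $|E|=O(B^2)$.

(c) The difference $Y_0-Y_p$ takes each value with probability at most $1/n$. Hence $|P_0\cap I(\nu)|\ge n/2$, and (a) gives $u_0\ge\nu$. The other claims follow from (a) and $P_k\supseteq P_{p-1}=I(2)$.

(d) Choose $i>k$ with $\xi=\xi_i$ maximal. If $\xi>u_k$, then $h_iI(2)+I(u_k)$ has at least $B^{u_k+2}$ elements, so $\omega_k\ge u_k+2$.

If $\xi\le u_k$, note that $h_iI(2)+I(\xi)$ has $B^{\xi+2-o(1)}$ points in $I(\xi+2)$. By (a), $u_k\ge\xi+2\ge\omega_k\ge u_k$. This case applies to $k=0$, since $\xi\le\nu\le u_0$. ∎

### 3.2 Predicting positions from rounded keys

For $0<\mu\le\nu$, bisect $[0,n)$ repeatedly into *$\mu$-windows* of a common length in $[B^\mu,2B^\mu)$. Let $\mathcal F_\mu$ record the window of each input key. Given $\mathcal F_\mu$, the keys are independent and uniform in their windows. The window of each $X_k(y)$ is $\mathcal F_\mu$-measurable.

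Let $\mathcal L_k(\mu,\gamma)$ be the following statement. There is an $\mathcal F_\mu$-measurable bipartite graph on two copies of the positions, of maximum degree at most $B^{\gamma+o(1)}$, which contains $(Y_0,Y_k)$ with probability $1-o(1)$.

In place of the degree bound, it suffices to have at most $nB^{\gamma+o(1)}$ edges with probability $1-o(1)$. Indeed, $Y_0$ and $Y_k$ are each uniform given the input, so we may delete the vertices whose degree exceeds $\log n$ times the average.

**Lemma 3.**

(a) *$\mathcal L_{k-1}(\mu,\gamma)$ implies $\mathcal L_k(\mu,\gamma+f_k(\mu))$.*

(b) *$\mathcal L_k(\mu,\gamma)$ implies $\mathcal L_k(\mu',(\gamma-\mu+\mu')^+)$ for $0<\mu'\le\mu$.*

*Proof.* (a) With probability $1-o(1)$, every window holds $O(B^\mu)$ keys. Then $\mathcal F_\mu$ confines the rank of each input key to an interval of that length. By Lemma 2(b), each edge has at most $B^{f_k(\mu)+o(1)}$ continuations that a tame key could take.

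(b) Keep an edge $(i,y)$ only if $X_0(i)$ and $X_k(y)$ lie in the same $\mu'$-window. The new graph is $\mathcal F_{\mu'}$-measurable and loses no true pair $(Y_0,Y_k)$.

Given $\mathcal F_\mu$, the keys at the neighbours of $y$ are independent. Each lies in a given $\mu'$-window with probability $O(B^{\mu'-\mu})$. Chernoff's inequality and a union bound over all $y$ and all windows give the required edge count. ∎

### 3.3 The smoothing estimate

For $0<\mu\le\nu$, put $s(\lambda)=\max\{\lambda,(\mu+\lambda)/2\}$ and define
$$\lambda_0=\nu,\qquad\lambda_k=\lambda_{k-1}-f_k(s(\lambda_{k-1})),\qquad d_k=\min\{\mu,(\mu+\lambda_k)/2\}. \tag{2}$$
The map $\lambda\mapsto\lambda-f_k(s(\lambda))$ is nondecreasing. Once $\lambda_{k-1}\le\mu$, the recursion becomes
$$d_k=d_{k-1}-f_k(d_{k-1})/2. \tag{3}$$
The right side of (3) is a strictly increasing bijection of $\mathbb R$.

**Proposition 4.** *If $K\le p-1$ and $\lambda_K>0$, then $\omega_K(\cdot)$ is constant on $[\mu/2,d_K]$.*

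*Proof.* Let $j$ be the first index with $\lambda_j\le\mu$, or let $j=K$ if there is none up to $K$. The statement $\mathcal L_0(\nu,0)$ is trivial. For $1\le k\le j$, Lemma 3 turns $\mathcal L_{k-1}(\lambda_{k-1},0)$ into $\mathcal L_k(\mu',(\mu'-\lambda_k)^+)$ for all $0<\mu'\le\lambda_{k-1}$. Hence $\mathcal L_j(\mu,2(\mu-d_j))$ holds. Fix its graph.

Let $m$ be the length of a $\mu$-window. Put $D_k=B^{d_k}$, $D=D_K$ and $D_*=B^\mu$. The index $*$ refers to the input, so $X_*=X_0$. Fix $d'$ with $\mu/2<d'<d_K$.

For $\tau\in D\mathbb Z\cap[0,n)$, let $\hat\tau$ be the number of keys in windows below that of $\tau$, plus the distance from $\tau$ to the left end of its window. This number is $\mathcal F_\mu$-measurable. By Chernoff's inequality, with probability $1-o(1)$ we have, for all $\tau$,
$$\text{each key }X\text{ with }|X-\tau|\le D\text{ has rank }\hat\tau+X-\tau+O(\sqrt m\log n). \tag{4}$$

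*Step 1: a vector field.* Fix a position $y$ and a value of $\tau$. A path $(y_*,y_j,\dots,y_K=y)$ is *admissible* if $(y_*,y_j)$ is an edge and, for $j<k\le K$,
$$y_k\in y_{k-1}+h_kI(2),\qquad \operatorname{dist}(y_k,\hat\tau+P_k)\le2D .$$
Admissibility depends only on $\mathcal F_\mu$.

Let $\chi:\mathbb R\to[0,1]$ be 1-Lipschitz, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Let $\chi_*:[0,n)\to[0,1]$ be $(\log n/m)$-Lipschitz, equal to $0$ within $m/\log n$ of the window endpoints, and equal to $1$ at distance at least $2m/\log n$ from them. Give an admissible path the weight
$$\chi_*(X_0(y_*))\prod_{k=j}^K\chi\Big(\frac{X_k(y_k)-\tau}{D_k}\Big).$$
Let $v_i$ be the largest weight of an admissible path with $y_*=i$, or $0$ if there is none.

Given $\mathcal F_\mu$, the input is uniform on a box, and $v=(v_i)$ is a Lipschitz vector field on this box. Each $v_i$ vanishes near the two faces normal to coordinate $i$. Integration by parts gives, for Lipschitz $\Phi$,
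$$\mathbb E[v\cdot\nabla\Phi]=-\mathbb E[\Phi\operatorname{div}v],\qquad
\mathbb E(\operatorname{div}v)^2=\mathbb E\sum_{i,l}\partial_lv_i\,\partial_iv_l. \tag{5}$$
For the second identity, mollify $v$ and integrate each term with $i\ne l$ by parts twice. The boundary terms vanish.

*Step 2: the divergence is small.* For $k\in\{*,j,\dots,K\}$, let $n_k$ be the number of positions that occur as $y_k$ on an admissible path of positive weight. We claim that
$$\sum_{y,\tau}n_k\le n(D_k/D)^2B^{o(1)}. \tag{6}$$

Let $j\le k<K$. Given $y_k$, positive weight forces $\tau$ to lie within $2D_k$ of $X_k(y_k)$. Since $D_k\le m$, this puts $\hat\tau$ in one of $O(1)$ intervals of length $O(D_k)$. By Lemma 2(b) and (3), there are at most $(D_k/D_{k+1})^2B^{o(1)}$ choices for $y_{k+1}$.

Given $y_*$, the degree bound leaves at most $(D_*/D_j)^2B^{o(1)}$ choices for $y_j$. Given $y_K$, there are $O(1)$ choices for $\tau$. Multiplying these bounds proves (6).

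Almost everywhere, $\nabla v_i=0$ if $v_i=0$. Otherwise $\nabla v_i$ is the gradient of the weight of one maximizing path. Let $\kappa_k(i)$ be the input index of the key $X_k(y_k)$ on that path. Then
$$|\partial_lv_i|\le\log n\sum_k D_k^{-1}\mathbf 1[l=\kappa_k(i)].$$
A pair $(i,l)$ with $l=\kappa_k(i)$ and $i=\kappa_{k'}(l)$ is determined by either of its members. There are therefore at most $\min(n_k,n_{k'})\le\sqrt{n_kn_{k'}}$ such pairs, and
$$\sum_{i,l}|\partial_lv_i\,\partial_iv_l|\le\log^2n\,\Big(\sum_k\frac{\sqrt{n_k}}{D_k}\Big)^2=O(\log^2n)\sum_k\frac{n_k}{D_k^2}.$$

By (5) and (6), $\mathbb E\sum_{y,\tau}(\operatorname{div}v)^2\le nB^{o(1)}/D^2$. For each input, only $O(n)$ pairs $(y,\tau)$ contribute. Cauchy–Schwarz gives
$$\mathbb E\sum_{y,\tau}|\operatorname{div}v|\le nB^{o(1)}/D. \tag{7}$$

*Step 3: conclusion.* Put
$$Z=\{z\in[\tau-D,\tau+D]:\operatorname{dist}(\hat\tau+z-\tau,\ y+P_K)\le B^{d'}\},\qquad
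\Phi=\int_{-\infty}^{X_K(y)}\mathbf 1_Z .$$
Let $\zeta$ be the largest measure that the $B^{d'}$-neighbourhood of $P_K$ has in an interval of length $2D$. Then $0\le\Phi\le\zeta$. Moreover $v\cdot\nabla\Phi=\mathbf 1_Z(X_K(y))\,v_i\ge0$, where $i$ is the input index of $X_K(y)$.

With probability $1-o(1)$, a random key $X$ is tame, follows an edge of the graph, satisfies (4), and has $\chi_*(X)=1$. For such a key, take $y=Y_K$ and $\tau$ within $D$ of $X$. Its true path is admissible and has weight $1$, and $X\in Z$. So it contributes $1$ to $\sum_{y,\tau}v\cdot\nabla\Phi$.

By (5) and (7), $(1-o(1))n\le\zeta nB^{o(1)}/D$. Thus $\zeta\ge DB^{-o(1)}$, and Lemma 2(a) gives $\omega_K(d_K)=\omega_K(d')$. Let $d'$ decrease to $\mu/2$. ∎

The rest of the lower bound is deterministic.

### 3.4 Solid levels

**Lemma 5.** *If levels $0,\dots,K$ are solid, then $u_K\ge w_K$.*

*Proof.* This holds for $K=0$. Suppose it first fails at $K$, and put $\Delta_k=(u_k-w_k)^+$. For $1\le k\le K$,
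$$f_k(d)\le\max(d,u_k)-u_{k-1}+2\le\max(d,w_k)-x_k+\Delta_k-\Delta_{k-1}. \tag{8}$$
By Lemma 1(c), we can choose $\mu\in(x_K,\mu_K)$ with $\phi_K(\mu)>\max(u_K,\mu/2)$.

Put $x_0=\nu$. Let $\lambda_k^*=x_k$ if $x_k\ge\mu$, and $\lambda_k^*=2\phi_k(\mu)-\mu$ otherwise. By Lemma 1,
$$s(\lambda^*_{k-1})\ge x_{k-1}\ge w_k,\qquad \lambda_k^*=\lambda_{k-1}^*-s(\lambda^*_{k-1})+x_k .$$
Induction, using (8) and the monotonicity of (2), gives $\lambda_k\ge\lambda_k^*-\Delta_k$.

Since $\Delta_K=0$, we get $\lambda_K>0$ and $d_K\ge\phi_K(\mu)>\max(u_K,\mu/2)$. But level $K$ is solid, so $\omega_K(d)=\max(d,u_K)$. This contradicts Proposition 4. ∎

Since $u_{p-1}=2<w_{p-1}$, some level must be split.

### 3.5 Split levels

Let $q\ge1$ be the first split level, and put $\beta=w_{p-1}+p-1$. By Lemmas 1(a) and 5,
$$p+1<\beta\le\nu,\qquad \omega_k=u_k\ge\beta-k\quad(k<q).$$
Define
$$t_k=2(\beta-k)-1-\omega_k,\qquad \rho(t)=3-2^{2-t}.$$
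Then $t_{k-1}-t_k=a_k$ and $t_k\ge t_{p-1}>1$. In particular $u_{p-1}=2<t_{p-1}+\rho(t_{p-1})$. Let $K\ge q$ be least with
$$u_K<t_K+\rho(t_K).$$

We will contradict Proposition 4 at level $K$. Run (3) backwards from $u_K$: put $b_K=u_K$, and define $b_{k-1}$ by $b_k=b_{k-1}-f_k(b_{k-1})/2$. Put
$$e_k=f_k(b_{k-1})-a_k\ge0,\qquad T_k=\sum_{k<i\le K}e_i .$$

**Lemma 6.** *We have $T_0<t_K$ and $b_0<\nu$.*

*Proof.* Put $\theta=2^{1-t_K}\in(0,1)$ and $g_k=b_k-t_k$. Then $g_K<\rho(t_K)=3-2\theta$. Define
$$z_k=\begin{cases}(g_K-g_k)+(\rho(t_k)-\rho(t_K)),&q\le k\le K,\\ 2(\beta-k-b_k),&0\le k<q.\end{cases}$$
Then $z_K=0$. By the choice of $K$, we have $u_k-b_k\ge z_k$ for $q\le k\le K$.

We show by downward induction that $z_{k-1}\ge z_k\ge0$, and that whenever $e_k>0$,
$$e_k\le1-z_k,\qquad z_{k-1}\ge z_k+\max\{z_k,\ \theta\min(1,T_{k-1})\}. \tag{9}$$

*The range $q\le k\le K$.* Here $g_k-g_{k-1}=(a_k-e_k)/2$. If $e_k>0$, then
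$$e_k\le b_{k-1}-u_k\le(a_k+e_k)/2-z_k .$$
This gives $g_k-g_{k-1}\ge z_k$. Since $a_k+e_k\le2$, it also gives $e_k\le1-z_k$.

In all cases $e_k\le a_k$. Hence $g_{k-1}\le g_k$ and $T_{k-1}\le t_{k-1}-t_K$, so
$$\rho(t_{k-1})-\rho(t_K)\ge2\theta(1-2^{-T_{k-1}})\ge\theta\min(1,T_{k-1}).$$
This proves the assertions for $k>q$.

For $k=q$, use $b_{q-1}\le b_q+1$ and $\omega_q\ge u_q+2$:
$$z_{q-1}\ge2(\beta-q-b_q)=t_q+1+\omega_q-2b_q\ge(3-g_q)+z_q .$$
Since $3-g_q\ge\max(z_q,2\theta)$, the assertions hold at $q$ as well. Also $z_{q-1}\ge2\theta$.

*The range $1\le k<q$.* Here $z_{k-1}=z_k+2-f_k(b_{k-1})\ge z_k\ge2\theta$. If $e_k>0$, then
$$f_k(b_{k-1})\le2+b_{k-1}-u_{k-1}\le2-z_{k-1}/2 ,$$
so $z_{k-1}\ge2z_k$. Also $e_k\le b_{k-1}-u_k\le1-z_{k-1}/2\le1-z_k$. This completes the induction.

In particular $z_0>0$, so $b_0<\beta\le\nu$.

Next, (9) gives by downward induction
$$z_k\ge\theta T_k\ \text{ if }T_k\le1,\qquad z_k\ge\theta2^{T_k-1}\ \text{ if }T_k\ge1 .$$
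Here we use $e_k\le1$. At the step where $T$ crosses $1$, we also use $1+T\ge2^T$ on $[0,1]$.

If all $e_k$ vanish, then $T_0=0$. Otherwise take the least $k$ with $e_k>0$. Then $z_k<1$ and $T_0\le T_k+1-z_k$. If $T_k\le1$, this is at most $2-\theta<1-\log_2\theta=t_K$. If $T_k>1$, it is at most $t_K+\log_2z_k+1-z_k<t_K$. ∎

Now take $\mu=\min(\nu,2u_K)$ in (2). We claim that $d_K>u_K$.

If $\mu=\nu$, then $d_0=\nu>b_0$, and (3) gives $d_K>b_K=u_K$.

Otherwise $4\le\mu=2u_K<\nu$. If $\lambda_{K-1}>\mu$, then $\lambda_K>2$ and the claim follows. So let $j$, with $1\le j<K$, be the first index with $\lambda_j\le\mu$. Then $\lambda_j>2$.

We check that $\lambda_j\ge t_j$. This is clear if $t_j\le2$. If $t_j>2$, then $t_{k-1}\le u_k$ for all $1\le k\le j$:

- for $k<q$, because $t_{k-1}\le\beta-k\le u_k$;
- for $k\ge q$, because $u_k\ge t_k+\rho(t_k)\ge t_k+2$.

Hence $t_k=t_{k-1}-f_k(t_{k-1})$ for these $k$. The $\lambda_k$ obey the same monotone recursion in this range, and $t_0\le\nu=\lambda_0$. So $\lambda_j\ge t_j$.

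By Lemma 6,
$$2b_j=\mu+t_j-t_K+T_j<\mu+\lambda_j=2d_j ,$$
and (3) again gives $d_K>u_K$.

Thus $d_K>u_K\ge\mu/2$, and in particular $\lambda_K>0$. Proposition 4 gives $\omega_K(d_K)=\omega_K(u_K)$, contradicting the definition of $u_K$. This proves the lower bound.

## 4. The upper bound

The case $p=1$ is trivial, so let $p\ge2$. Call a quantity *negligible* if it is $n^{-\omega(1)}$, uniformly in the positions and thresholds involved. An event holds *with overwhelming probability* (w.o.p.) if its failure probability is negligible.

### 4.1 The gaps

Put $\nu=\nu_p$ and $B=n^{1/\nu}$. Use (1) with $\ell_k=2+k\varepsilon$, for a small fixed $\varepsilon>0$. By continuity and Lemma 1, $w_{p-1}=2+O(\varepsilon)$, and for $k\le p-1$,
$$0<x_k<w_k,\qquad w_k<x_{k-1}\quad(k\ge2). \tag{10}$$
The $\mu_k$ are nonincreasing, and $\mu_k<\mu_{k-1}$ whenever $\mu_k<\nu$.

Define
$$\sigma_i(\mu)=\phi_{i-1}(\mu)-\phi_i(\mu)=(\phi_i(\mu)-x_i)^+ .$$
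This is a Lipschitz function that vanishes for $\mu\le x_i$ and increases strictly for $\mu\ge x_i$. If $j$ is the first index with $x_j\le\mu$, then
$$2\sigma_j(\mu)=\mu-x_j,\qquad 2\sigma_i(\mu)=\sigma_{i-1}(\mu)+x_{i-1}-x_i\quad(i>j). \tag{11}$$

Let $\pi_0,\pi_1,\dots$ be the primes $2,3,\dots$. For $1\le K\le p-1$, let

- $A_{0,K}$ be the largest power of $\pi_0$ not exceeding $B^{2w_K-\mu_K}$;
- $A_{i,K}$, for $1\le i<K$, be the largest power of $\pi_i$ not exceeding $B^{\sigma_i(\mu_K)}$.

The gaps are
$$h_K=\prod_{i=0}^{K-1}A_{i,K}\quad(K<p),\qquad h_p=1 .$$
By Lemma 1(c), $h_K=\Theta(B^{2w_K-\phi_{K-1}(\mu_K)})=\Theta(B^{x_K})$, so the gaps decrease for large $n$. Each $A_{i,K}$ is nonincreasing in $K$. Therefore, for $1\le i<K$,
$$A_{i,K}\text{ is coprime to }h_i\text{ and divides }h_{i+1},\dots,h_K. \tag{12}$$

For example, take $p=4$ and let $\varepsilon\to0$. Then $h_1$ is a power of $2$ near $n^{11/18}$. The gap $h_2$ is a power of $2$ near $n^{2/9}$ times a power of $3$ near $n^{7/36}$. The gap $h_3$ is a power of $3$ near $n^{1/12}$ times a power of $5$ near $n^{5/36}$.

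**Proposition 7.** *For $1\le K\le p-1$, w.o.p. every key is within $B^{w_K+o(1)}$ of its final position after pass $K$.*

This implies the upper bound. If all keys are within $W$ of their final positions, inverted pairs are less than $2W$ apart, so a pass with gap $h$ makes at most $2nW/h$ exchanges. The first pass makes at most $n^2/h_1$. So w.o.p. the total is at most $nB^{2+O(\varepsilon)+o(1)}$. The same bound holds in expectation, and $\varepsilon$ is arbitrary.

We prove Proposition 7 by induction on $K$. Let $j\le K$ be the first index with $x_j\le\mu_K$. Fix $\delta>0$ so small that $\mu_K+2\delta<x_{j-1}$ if $j>1$, and $\mu_K+2\delta<\mu_{K-1}$ if $\mu_K<\nu$.

### 4.2 Tokens and rounding errors

Fix an integer $\tau\le n/2+1$. Call the keys below $\tau$ *tokens*, and let $t$ be their number. The *bit* at a position indicates whether it holds a token.

Let $N_i(r)$ be the number of tokens in class $r$ modulo $h_i$ during pass $i$, where $0\le r<h_i$. After the pass they fill that class up to, but not including, its *pointer* $r+h_iN_i(r)$.

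It suffices to prove that, for every $r$, w.o.p.
$$|h_KN_K(r)-t|\le B^{w_K+O(\delta)}. \tag{13}$$
Indeed, a key in $[\tau-1,\tau)$ lies between the pointers of its class for the thresholds $\tau-1$ and $\tau$. W.o.p. there are at most $\log^2n$ such keys. Reversing the array and replacing each key $X$ by $n-X$ handles the keys above $n/2$. Finally, $\delta$ is arbitrarily small.

Fix $r$. Write $A_i=A_{i,K}$ and $G_i=A_0\cdots A_{i-1}$, so that $G_i$ divides $h_i$ and $G_K=h_K$. Let $M_i$ count the tokens entering pass $i$ at positions congruent to $r$ modulo $G_i$.

For a class $s$ modulo $h_i$ with $s\equiv r\pmod{G_i}$, let $c_s\in[0,A_i)$ solve $s+c_sh_i\equiv r\pmod{A_i}$. Put
$$\psi_s(N)=\#\{0\le c<N:c\equiv c_s\ (\mathrm{mod}\ A_i)\}-N/A_i,\qquad \Sigma_i=\sum_s\psi_s(N_i(s)).$$
Each $\psi_s$ has period $A_i$ and satisfies $|\psi_s|\le1$. The sum has $h_i/G_i$ terms. Counting tokens after pass $i$ gives $M_{i+1}=M_i/A_i+\Sigma_i$. For $1\le i<j$ we have $A_i=1$ and $\Sigma_i=0$. Hence
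$$h_KN_K(r)=G_1M_1+\sum_{i=j}^{K-1}G_{i+1}\Sigma_i. \tag{14}$$

We have $G_i=\Theta(B^{2w_K-\phi_{i-1}(\mu_K)})$. For $j\le i<K$ we also have $A_i^2=\Theta(B^{\phi_{i-1}(\mu_K)-x_i})$, so
$$G_{i+1}\sqrt{h_i/G_i}=\Theta(B^{w_K}). \tag{15}$$
Thus we need square-root cancellation in each $\Sigma_i$.

### 4.3 Limited dependence

Suppose that $Z_1,Z_2,\dots$ are functions of independent variables, and that each variable influences at most $\Delta$ of them. Finner's inequality [3] states that $\mathbb E\prod_a Z_a\le\prod_a(\mathbb EZ_a^\Delta)^{1/\Delta}$ when all $Z_a\ge0$. Apply it to exponentials in the usual proof of Bernstein's inequality. For $|Z_a|\le1$ this gives, w.o.p.,
$$\Big|\sum_a(Z_a-\mathbb EZ_a)\Big|\le\Delta\Big(1+\sqrt{\textstyle\sum_a\operatorname{Var}Z_a}\Big)\log^2n. \tag{16}$$

Our independent *source variables* will be either the input bits or, after conditioning, the counts $N_j(s)$.

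Suppose that for each pass $l<i$, from the sources onward, every $N_l(s)$ lies w.o.p. in a prescribed interval of at most $R_l$ integers. Define the *clamped process* as follows. In each such pass, replace each count by the nearest integer in its interval, and put that many tokens at the start of the class. This process agrees with the true one w.o.p. So the means and variances of bounded quantities in the two processes differ negligibly.

**Lemma 8.** *Let $i\le k\le p-1$, and fix a residue class modulo $\prod_{l<i}A_{l,k}$. In the clamped process, each source variable influences at most $\prod_l\lceil R_l/A_{l,k}\rceil$ of the bits entering pass $i$ in this class. The last product is over the clamped passes.*

*Proof.* After pass $l$, only $R_l$ consecutive positions of each class can have nonconstant bits. Influence travels along a sequence of such positions, one for each pass, and each pass changes the position by a multiple of its gap.

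By (12), the position after pass $l$ must already have the target residue modulo $A_{l,k}$. Since $h_l$ is coprime to $A_{l,k}$, at most $\lceil R_l/A_{l,k}\rceil$ positions qualify at that step. ∎

Take $k=K$, and suppose that $R_l\le A_lB^{O(\delta)}$ for all clamped passes. Then Lemma 8, (15) and (16) show that, for $j\le i<K$, w.o.p.
$$G_{i+1}|\Sigma_i-\mathbb E\Sigma_i|\le B^{w_K+O(\delta)}. \tag{17}$$

### 4.4 The case $\tau\le B^{\mu_K+2\delta}$

Here the sources are the input bits. First,
$$\mathbb EN_i(s)=\tau/h_i+O(1). \tag{18}$$
To see this, pad the array on the right with non-tokens. Shifting it one place to the right and prepending a token commutes with every pass. The shifted input is a cyclic rotation of the original input with one token added. Adding a token to the input adds one token to one class in each pass. So the differences $\mathbb EN_i(s-1)-\mathbb EN_i(s)$, for $1\le s<h_i$, are nonnegative and sum to at most $1$. This proves (18).

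Next we show, by induction on $i<K$, that w.o.p.
$$|N_i(s)-\tau/h_i|\le A_iB^{O(\delta)}.$$
Clamp the earlier passes to these intervals. By Lemma 8, we may apply (16) with $\Delta=B^{O(\delta)}$ to the bits entering class $s$. It remains to bound the sum of their variances by $A_i^2B^{O(\delta)}$.

- If $i\le j$, the sum is at most $\tau/h_i+O(1)$. This suffices, by (11) and the choice of $j$.
- If $i>j$, the nonconstant bits lie in an interval of length $h_{i-1}A_{i-1}B^{O(\delta)}$. By (11), at most $A_i^2B^{O(\delta)}$ of them lie in class $s$.

Thus (17) holds. The variables $M_1$ and $t$ are binomial, and $G_1\tau\le B^{2w_K+2\delta}$. So w.o.p. $G_1M_1$ and $t$ are also within $B^{w_K+O(\delta)}$ of their means. Now (14) and (18) give (13).

### 4.5 The case $\tau>B^{\mu_K+2\delta}$

Here $\mu_K=2w_K<\nu$. Hence $G_1=1$, $M_1=t$ and $j<K$. Put $\mu=\mu_K+\delta$. We condition on all but about $B^\mu$ of the input bits. The remaining noise will be small enough for Lemma 8, yet large enough to make the counts nearly uniform modulo $A_i$.

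*Step 1: pointers are equidistributed.* Let $2\le i<K$. A *band of width $R$* consists of the integers $s+h_{i-1}(N_{i-1}(s)+c)$, where $s$ runs over all classes and $c$ runs over $R\ge1$ consecutive integers. W.o.p., for every threshold,
$$\text{each band of width }R\text{ has }(1+o(1))Rh_{i-1}/h_i\text{ points in each class modulo }h_i. \tag{19}$$

To prove this, let $U$ consist of the negative integers and the token positions after pass $i-1$. By the induction hypothesis for pass $i$, the set $U$ and the half-line $(-\infty,t)$ differ in count by at most $B^{w_i+o(1)}/h_i$ in each class modulo $h_i$. A band is the difference of two nested translates of $U$ that are $Rh_{i-1}$ apart. Since $w_i<x_{i-1}$, (19) follows.

Now reveal the input positions of the keys in increasing order of key, up to rank $3n/4$. W.o.p. the unrevealed positions stay balanced among the classes modulo $h_1$ throughout, and (19) holds for each revealed set of keys. After each pass, the next key sits at the pointer of its class.

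Consequently, while these conditions hold, (19) with $R=1$ shows that the next key enters any given class of any pass $i<K$ with conditional probability $(1+o(1))/h_i$. Apply Chernoff's inequality for adapted indicators. W.o.p., any $M$ keys with consecutive ranks below $3n/4$ put
$$\text{between }\frac{M}{2h_i}-\log^2n\ \text{ and }\ \frac{2M}{h_i}+\log^2n\ \text{ keys in each class of each pass }i<K. \tag{20}$$

*Step 2: independent noise at pass $j$.* Call a key *outer* if it is within $B^{\mu+\delta}$ of $\tau$, and *inner* if it is within $B^\mu$ of $\tau$. Both windows lie in $[0,2n/3]$.

Condition on which input keys lie below, in and above the outer window. This fixes the set of positions of outer keys after each pass. By (20), w.o.p. each class in a pass before $j$ holds $O(\log^2n)$ outer keys. So each outer key has only polylogarithmically many possible routes through these positions up to pass $j$. Likewise, each of these positions lies on only polylogarithmically many routes.

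Call two outer keys *neighbours* if they have routes that share a class in a pass before $j$. Each key has polylogarithmically many neighbours. Call an inner key *isolated* if it has no inner neighbour.

The outer keys are inner independently, each with probability $B^{-\delta}$. By (20), at most $B^{\mu+\delta-x_j+o(1)}$ of them can reach a given class of pass $j$. The expected number of these that are inner but not isolated is at most $B^{\mu-\delta-x_j+o(1)}$. By (16), this number is $o(B^{\mu-x_j})$ w.o.p. By (20), each class receives $\Theta(B^{\mu-x_j})$ inner keys. So w.o.p. it receives $\Theta(B^{\mu-x_j})$ isolated keys.

Condition further on which keys are inner, and on the input bits of all keys except the isolated ones. An isolated key is the only inner key in its class in each pass before $j$. Its route is therefore fixed, and its bit affects no other bit entering pass $j$. So the counts $N_j(s)$ are now independent. Each is a constant plus a sum of $\Theta(B^{2\sigma_j(\mu)})$ independent fair bits. These counts are our sources.

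From now on, probabilities are conditional. By Markov's inequality, we may discard a negligible set of conditionings and assume that all the events above still hold w.o.p.

*Step 3: propagation.* We claim that, for $j\le i<K$, each $N_i(s)$ agrees w.o.p. with a sum of independent, possibly constant, bits whose total variance is $B^{2\sigma_i(\mu)+o(1)}$. In particular, it lies w.o.p. in a prescribed interval of $B^{\sigma_i(\mu)+o(1)}$ integers.

Step 2 is the case $i=j$. Let $i>j$, and clamp passes $j,\dots,i-1$. For these passes $l$ we have $x_l<\mu<\mu_i$, so $\sigma_l(\mu)<\sigma_l(\mu_i)$. Hence $R_l\le A_{l,i}$. By Lemma 8 with $k=i$, the clamped bits entering a given class of pass $i$ depend on disjoint sets of sources. They are therefore independent.

We must show that their total variance is $VB^{o(1)}$, where by (11)
$$V=B^{2\sigma_i(\mu)}=\Theta\big(B^{\sigma_{i-1}(\mu)}h_{i-1}/h_i\big).$$
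The bit at a position $s'+ch_{i-1}$ is $\mathbf 1[N_{i-1}(s')>c]$. Let $z$ be the distance from $c$ to the mean of $N_{i-1}(s')$, measured in standard deviations.

Bits with $z>\log n$ have negligible variance, by Bernstein's inequality. W.o.p. all positions with $z\le\log n$ lie in one band of width $B^{\sigma_{i-1}(\mu)+o(1)}$. By (19), at most $VB^{o(1)}$ of them lie in our class. This proves the upper estimate.

For the lower estimate, take the band that starts at the pointers and whose width is the least of the standard deviations, rounded down. By (19), the expected number of its points in our class is at least $VB^{-o(1)}$.

Fix a small $\gamma>0$. A position with $z>\gamma\sqrt{\log n}$ lies in this band with probability at most $n^{-\gamma^2/3}$, and with negligible probability if $z>\log n$. Such positions contribute at most $VB^{o(1)}n^{-\gamma^2/3}$ to the expectation. So at least $VB^{-o(1)}$ positions of our class have $z\le\gamma\sqrt{\log n}$.

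The standard deviations are at least a fixed power of $n$. By the Berry–Esseen theorem, each of these bits therefore has variance at least $n^{-\gamma^2}$, provided $\gamma$ is small. Letting $\gamma\to0$ proves the claim.

*Step 4: cancellation.* Step 3 gives $R_l\le A_lB^{O(\delta)}$, so (17) holds. It remains to bound $\mathbb E\Sigma_i$ for $j\le i<K$.

A sum $N$ of independent bits satisfies
$$\big|\mathbb Ee^{2\pi\sqrt{-1}\,aN/A}\big|\le\exp\big(-\Omega(\operatorname{Var}N/A^2)\big)\qquad(a=1,\dots,A-1).$$
Since $\sigma_i(\mu)>\sigma_i(\mu_K)$, Step 3 shows that $N_i(s)$ is uniform modulo $A_i$ up to negligible error. Thus, up to negligible error,
$$\mathbb E\psi_s(N_i(s))=\frac{(A_i-1)/2-c_s}{A_i}.$$

The classes $s$ in $\Sigma_i$ form an arithmetic progression whose difference $G_i$ is coprime to $A_i$. So $c_s$ takes every value exactly once in any $A_i$ consecutive terms, and the displayed means of these terms sum to zero. Hence $\mathbb E\Sigma_i=O(A_i)$. By (10),
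$$G_{i+1}|\mathbb E\Sigma_i|=O(G_iA_i^2)=O(B^{2w_K-x_i})=O(B^{w_K}).$$

Together with (14) and (17), this gives (13). Proposition 7 follows, and with it the Theorem. ∎
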